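\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\al{\alpha}
\def\la{\lambda}
\def\si{\sigma}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\sN{{\mathfrak S}_N}
\def\sinf{{\mathfrak S}_{\mathbb N}}
\def\cH{{\cal H}}
\def\cC{{\cal C}}
\def\cE{{\cal E}}
\def\End{\operatorname{End}}
\def\Mat{\operatorname{Mat}}
\def\Tr{\operatorname{Tr}}
\def\Ad{\operatorname{Ad}}
\def\id{\operatorname{id}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\title{Schur--Weyl duality for all nonfaithful irreducible
representations of the infinite symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tsilevich and Vershik proved a duality between $SL(2,\C)$ and the
infinite symmetric group $\sinf$ in inductive limits of tensor powers
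under equivariant embeddings. We remove the equivariance assumption and
treat all ranks. An irreducible representation of the Glimm algebra,
restricted to $\sinf$, either has no irreducible subrepresentations,
or satisfies the Schur--Weyl duality with a compact group, or involves a
noncommutative torus and satisfies the duality up to a finite group.
Allowing graded tensors, we obtain in this way every irreducible
representation of $\sinf$ that is not faithful on the group algebra. The
third case occurs neither for two rows nor for incomplete tensor
products. In particular, every irreducible two-row representation belongs
to a unique Schur--Weyl duality. We also construct representations in which
the limit of the Coxeter--Laplace operator takes its extreme value
$2\log2$.
\end{abstract}

\section{Introduction}

\subsection{General setting}

Consider a chain of isometries
$(\C^2)^{\otimes N}\hookrightarrow(\C^2)^{\otimes(N+2)}$ commuting with
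$\sN\times SL(2,\C)$. The main theorem of Tsilevich and Vershik
\cite[Theorem~1]{TV} decomposes its limit as
\beq\label{old}
\cH=\bigoplus_k\Pi_k\otimes M_{k+1},
\eeq
with $\Pi_k$ irreducible under $\sinf$ and $M_{k+1}$ irreducible under
$SL(2,\C)$; the two actions generate mutual commutants. Here the dual
group is built into the construction, and the representations $\Pi_k$
are very special: they are inductive limits of irreducible representations
of finite symmetric groups. The serpentine representation of \cite{TV2}
belongs to the same class. We ask which irreducible representations of
$\sinf$ take part in a duality of this kind, and what remains of
\eqref{old} when no symmetry is prescribed.

There are several related results. In the representation given by an
invariant pure state, a compact gauge group and the algebra of its
invariants are mutual commutants \cite{DHR}. Noninvariant states were
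studied in \cite{AHKT} under an assumption of asymptotic abelianness, and
product states were studied by Baker and Powers \cite{BP}. A duality in
stationary tensor products, due to Olshanski, is described in
\cite[Sec.~4.7]{Ner}. We assume neither invariance, nor stationarity, nor a
product structure.

Our method is a reduction to ergodic actions of compact groups. For
covariant representations, such a reduction goes back to Landstad
\cite{La}. The ergodic actions of $SU(2)$ were classified by Wassermann
\cite{Wa}, and his theorem would suffice for two rows. For more rows we need
a finiteness theorem for ergodic actions of arbitrary semisimple groups, a
question going back to \cite{HLS}. We know of no published proof, so we give
one in Section~\ref{ergodic}.

\subsection{Main results}

Let $V=\C^{p|q}$ be a graded space and $G=U(p)\times U(q)$; the ordinary
tensors correspond to $q=0$. The group $\sinf$ maps to the Glimm algebra
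$A=\bigcup_N\End V^{\otimes N}$, and $G$ acts on $A$ by automorphisms
$\al_g$. As the infinite tensor powers of $V$ we take the irreducible
representations $\pi$ of $A$. For $q=0$ all of them are allowed, and for
$q>0$ we require the $q$th column of the Young diagrams to grow
(Definition~\ref{def:module}). We call them {\it tensor modules}. The
{\it dual group} of $\pi$ is
$$
K=\{g\in G:\pi\circ\al_g\simeq\pi\}.
$$
It acts projectively in the space $\cH$ of $\pi$ and commutes with $\sinf$.

Theorem~\ref{th:main} shows that a single irreducible
$\sinf$-subrepresentation forces the whole module to split into irreducibles.
In this case $K$ is compact, $\sinf$ and $K$ generate mutual commutants, and
\beq\label{new}
\cH=\bigoplus_\mu\Pi_\mu\otimes M_\mu,
\eeq
unless two commuting elements of $K$ act by operators whose commutator has
infinite order. In this exceptional case the duality still holds up to a
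finite group.

Theorem~\ref{th:complete} shows that the irreducible components of tensor
modules are exactly the irreducible representations of $\sinf$ that are not
faithful on $\C[\sinf]$. For two rows there is no exceptional case. Thus
every irreducible two-row representation occurs in a unique decomposition
\eqref{new} and determines, up to conjugacy, a closed subgroup of
$PU(2)=SO(3)$. All closed subgroups arise. The representations in
\eqref{old} give only $SO(3)$ itself.

In Theorem~\ref{th:chains} we return to inductive limits. The rank and the
jumps are arbitrary, and equivariance is replaced by a weaker condition,
which holds also for every embedding $v\mapsto v\otimes\xi$. Such a limit
either has no irreducible subrepresentations or satisfies \eqref{new} with
an explicitly given compact group. For the chains of \cite{TV} this is
\eqref{old}.

Section~\ref{examples} shows that all the cases occur, and that the finite
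defect in the exceptional case cannot be removed. In Section~\ref{laplacian}
we answer the question of \cite[Sec.~6]{TV} on the extreme value of the
Coxeter--Laplace operator. Faithful irreducible representations cannot be
realized over a finite-dimensional $V$, and we prove nothing about them.

\subsection{Notation}

Representations of groups are unitary, and representations of algebras are
unital $*$-representations. The irreducible $\sN$-module with diagram $\la$
is $S^\la$, and $\la'_j$ is the length of the $j$th column of $\la$. A
diagram $\la$ {\it occurs} in a representation of $\sinf$ if the restriction
to ${\mathfrak S}_{|\la|}$ contains $S^\la$. We put $s_k=(k,k+1)$. For a
compact group $L$, we write $L^0$ for the identity component and $X^L$ for
the invariants in $X$; Haar measures have mass one. The center of an algebra
$R$ is $Z(R)$, and a prime on a set of operators denotes the commutant.

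\section{Tensor modules of the infinite symmetric group}
\label{modules}

Let $V=V_0\oplus V_1$, where $V_0=\C^p$ and $V_1=\C^q$. The generator $s_k$
acts on the $k$th and $(k+1)$th factors of $V^{\otimes N}$ by
$v\otimes w\mapsto\pm w\otimes v$, with the minus sign when $v,w\in V_1$.
This action commutes with $G=U(p)\times U(q)$. Put $A_N=\End V^{\otimes N}$
and $A=\bigcup A_N$, and let $\al_g=\Ad g^{\otimes N}$ on $A_N$.

We use the following facts from \cite{BR,Se}. We have
$V^{\otimes N}=\bigoplus S^\la\otimes V_\la$, where $V_\la\ne0$ if and only
if $\la_{p+1}\le q$. If moreover $\la_p\ge q$, then the character of the
$G$-module $V_\la$ is
\beq\label{factor}
s_\beta(x)\,s_\gamma(y)\prod_{i\le p,\;j\le q}(x_i+y_j),\qquad
\beta=(\la_i-q)_{i\le p},\quad\gamma=(\la'_j-p)_{j\le q}.
\eeq
Here $s_\beta,s_\gamma$ are Schur functions, and the product is the
character of a $G$-module of dimension $2^{pq}$.

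For $q>0$, let $F_{N,l}\in\C[\sN]$ be the central projection corresponding
to the diagrams with $\la'_q\ge l$. Let $F^{(k)}_{N,l}$ be the similar
projection for the group of permutations of $\{k+1,\dots,N\}$. By the
branching rule,
\beq\label{branch}
F_{N,l+k}\le F^{(k)}_{N,l}\le F_{N,l}\le F_{N+1,l}.
\eeq
For $q=0$ we set all these projections equal to $1$.

\begin{definition}\label{def:module}
A representation $\pi$ of $A$ has long columns if $\pi(F_{N,l})\to1$
strongly as $N\to\infty$ for every $l$. A tensor module over $V$ is an
irreducible representation of $A$ with long columns.
\end{definition}

For $q=0$ the algebra $A^G$ is spanned by permutations. For $pq>0$ it is
larger, but the difference disappears in the limit.

\begin{proposition}\label{prop:parity}
If $\pi$ has long columns, then $\pi(\sinf)''=\pi(A^G)''$.
\end{proposition}

\begin{proof}
Let $z_n$ act in the $n$th factor as $1$ on $V_0$ and $-1$ on $V_1$. The
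joint eigenspaces of $z_1,\dots,z_N$ are permuted copies of the spaces
$V_0^{\otimes a}\otimes V_1^{\otimes(N-a)}$. The classical Schur--Weyl
duality for these spaces shows that $A^G$ is generated by the permutations
and $z_1$. So it suffices to prove that $\pi(z_1)\in\pi(\sinf)''$, and we may
assume that $p,q>0$.

Fix a diagram $\nu$ with $N-1$ cells, $\nu_{p+1}\le q$, and
$\nu'_q\ge l>p$. Put $m=\dim V_\nu$. On
$V_\nu\otimes V=\bigoplus_\la V_\la$, the element $X=\sum_{n<N}(n,N)$ acts
in $V_\la$ as the content of the cell $\la/\nu$. Either this cell lies in
the first $p$ rows and has content at least $q+1-p$, or it lies in the first
$q$ columns and has content at most $q-l-1$. Let $Y$ act in $V_\la$ as $1$
in the first case and as $-1$ in the second. If $c$ is the midpoint of the
two bounds, then $(X-c)Y=|X-c|\ge(l-p)/2$.

The partial trace of $z_N\cdot(n,N)$ over the last factor is the identity.
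Hence, taking traces in $V_\nu\otimes V$, we get
$$
\Tr z_N=(p-q)m,\qquad\Tr Xz_N=(N-1)m.
$$
The same two identities for ordinary tensors of rank $p$ say that
$$
\sum_{\beta^+}s_{\beta^+}(1^p)=p\,s_\beta(1^p),\qquad
\sum_{\beta^+}\operatorname{cont}(\beta^+/\beta)\,s_{\beta^+}(1^p)
=|\beta|\,s_\beta(1^p),
$$
where $\beta^+$ is obtained from $\beta$ by adding a cell. Apply this to the
diagrams $\beta,\gamma$ attached to $\nu$ in \eqref{factor}. Since
$|\beta|+|\gamma|+pq=N-1$, we obtain
$$
\Tr Y=(p-q)m,\qquad
\Tr XY=(|\beta|+pq)m+(|\gamma|+pq)m=(N-1+pq)m.
$$
Therefore,
$$
pqm=\Tr(X-c)(Y-z_N)=\tfrac12\Tr|X-c|(Y-z_N)^2
\ge\tfrac{l-p}4\Tr(Y-z_N)^2.
$$

By \eqref{factor}, $V_\nu\otimes V\simeq M\otimes E$ as a $G$-module, where
$M$ is irreducible of dimension $2^{-pq}m$ and $\dim E=2^{pq}(p+q)$. Every
irreducible $M_1\subset M\otimes E$ satisfies $M\subset M_1\otimes E^*$, so
$\dim M_1\ge\dim M/\dim E$. Since $Y-z_N$ commutes with $G$, this bounds the
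multiplicities of its eigenvalues from below. It follows that
$\|Y-z_N\|^2\le C/(l-p)$, where $C$ depends only on $p,q$.

The direct sum of the operators $Y$ over all such $\nu$ comes from
$\C[\sN]$. Conjugating by a permutation, we see that $z_1F^{(1)}_{N,l}$ is
within $\sqrt{C/(l-p)}$ of a contraction in the image of $\C[\sN]$. Now let
$N\to\infty$, using \eqref{branch}, and then $l\to\infty$.
\end{proof}

\begin{proposition}\label{prop:occurs}
An irreducible representation $\si$ of $\sinf$ is contained in a tensor
module if and only if it is not faithful on $\C[\sinf]$. If all diagrams
occurring in $\si$ have at most $d$ rows, one can take $V=\C^{d|0}$.
\end{proposition}

\begin{proof}
No diagram with $\la_{p+1}>q$ occurs in a tensor module, which gives the
necessity. If $\si$ is not faithful, then some diagram does not occur in it,
and neither does any larger one. Hence only a finite number $q$ of columns
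have unbounded length in the occurring diagrams. Let $p$ be a bound for the
length of the next column. Then $\si$ factors through the image of
$\C[\sinf]$ in $A$.

Extend a vector state of $\si$ to a pure state of the norm closure of $A$.
Its GNS representation $\pi$ is irreducible and contains $\si$. The
projection $\lim_N\si(F_{N,l})$ is central and nonzero, so it equals $1$. By
\eqref{branch}, $F^{(k)}_{N,l}\to1$ in $\si$. As $F^{(k)}_{N,l}$ commutes
with $A_k$, the same convergence holds on the vectors $\pi(a)v$ with
$a\in A_k$ and $v$ in the space of $\si$. By \eqref{branch} again, $\pi$ has
long columns.
\end{proof}

\section{Ergodic actions of compact Lie groups}
\label{ergodic}

In this section a compact Lie group $L$ of dimension $n$ acts continuously
on a unital $C^*$-algebra $R$. The action is assumed to be {\it ergodic}:
$R^L=\C$. Averaging gives a faithful invariant state $\tau$. By the theorem
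of H{\o}egh-Krohn, Landstad, and St{\o}rmer \cite{HLS}, {\it $\tau$ is a
trace, and the multiplicity in $R$ of an irreducible $L$-module does not
exceed its dimension}. Let $R_0$ be the dense $*$-subalgebra of $L$-finite
elements.

Below, $X$ denotes a finite-dimensional invariant self-adjoint subspace of
$R_0$ containing $1$, and $X^m$ is the span of the products of $m$ elements of
$X$. If $L$ is connected, the highest weights in $X^m$ are $O(m)$. So the
multiplicity bound and Weyl's dimension formula give
\beq\label{growth}
\dim X^m=O(m^n).
\eeq
If $y_1,\dots,y_r$ is an orthonormal basis of an invariant subspace of $R_0$,
then $\sum y_i^*y_i=\sum y_iy_i^*=r$, because both sums are invariant.

\begin{lemma}\label{lem:trace}
Let $L$ be connected. If a completely positive map $\Psi:R\to R$ extends to
a trace class operator in $L^2(R,\tau)$, then $\Tr\Psi\ge0$.
\end{lemma}

\begin{proof}
Take an orthonormal basis $y_1,\dots,y_r$ of $X^m$ containing a basis of
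$X^{m-1}$, and let $P$ be the projection onto $X^m$. Consider the operator
$a=r^{-1}\sum_{i,j}\langle\,\cdot\,,y_i^*y_j\rangle\,y_i^*y_j$. By complete
positivity,
$$
\Tr a\Psi=r^{-1}\tau\Big(\sum_{i,j}y_i\Psi(y_i^*y_j)y_j^*\Big)\ge0.
$$
Further, $\langle ax,x\rangle=r^{-1}\sum_i\|P(y_ix)\|_2^2\le\|x\|_2^2$. For
$x\in X$, the difference of the two sides is at most
$(1-\dim X^{m-1}/\dim X^m)\|x\|^2$. By \eqref{growth}, this tends to zero
along a subsequence of $m$. Letting $X$ exhaust $R_0$, we obtain a sequence
of operators $0\le a\le1$ converging strongly to $1$, and
$\Tr a\Psi\to\Tr\Psi$.
\end{proof}

The next proof plays a trace estimate against the high multiplicity of
eigenvalues, an idea familiar from the work of Sarnak and Xue \cite{SX}.

\begin{proposition}\label{prop:semisimple}
If $L$ is connected and semisimple and $Z(R)=\C$, then $R$ is a matrix
algebra.
\end{proposition}

\begin{proof}
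Put $b=2n+2$, and fix $d_0$ with $\log d_0>2n(b+1)$. Call a nontrivial
irreducible $L$-module {\it small} if its dimension is less than $d_0$, and
{\it large} otherwise. There are finitely many small modules, so their
isotypic components span a finite-dimensional subspace of $R$. Since
$Z(R)=\C$, we can choose $X$ so that no nonzero element of this subspace
commutes with $X$.

Let $x_1,\dots,x_k$ be a self-adjoint orthonormal basis of $X$. Put
$\Phi(y)=k^{-1}\sum x_iyx_i$ and $\cE=1-\Phi$. The operator $\cE$ is bounded
in $L^2(R,\tau)$, commutes with $L$, and satisfies
\beq\label{energy}
\langle\cE y,y\rangle=\frac1{2k}\sum_i\|x_iy-yx_i\|_2^2.
\eeq
Let $\Delta\ge0$ be the Casimir operator of a bi-invariant metric on $L$.
Then $e^{-s\Delta}=\int h_s(g)\al_g\,dg$, where $h_s>0$ is the heat kernel.
By the multiplicity bound, the function
$$
\Theta(t,s)=\Tr e^{-t\cE-s\Delta},\qquad t\ge0,\ s>0,
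$$
is finite and smooth. We claim that
\beq\label{two}
\Tr s\Delta\,e^{-t\cE-s\Delta}\le\frac n2\,\Theta(t,s),\qquad
\Theta(t,s)\ge c\,t^{-n}\,\Theta(0,s)\quad(t\ge1),
\eeq
with $c>0$ independent of $t,s$.

The Ricci curvature of $L$ is nonnegative, so the Li--Yau inequality
\cite{LY} gives $\partial_sh_s+\frac n{2s}h_s\ge0$. Thus the map
$(\frac n{2s}-\Delta)e^{-s\Delta}$ is completely positive. So is
$e^{-t\cE}=e^{-t}\sum_jt^j\Phi^j/j!$. Lemma~\ref{lem:trace}, applied to their
product, gives the first inequality.

For the second, write $\Phi^{2m}(y)=\sum_wwyw^*$, where $w$ runs over the
words of length $2m$ in the letters $x_i/\sqrt k$. Put $w_0=w-\tau(w)$. The
element $\sum\overline{\tau(w)}\,w_0$ is invariant and has zero trace, so it
vanishes. Hence
$$
\Phi^{2m}(y)=\Big(\sum_w|\tau(w)|^2\Big)y+\sum_ww_0yw_0^*.
$$
The coefficient of $y$ is the squared Hilbert--Schmidt norm of the Gram
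matrix of the words of length $m$. This matrix has trace $1$ and rank
$\dim X^m$, so the coefficient is at least $1/\dim X^m$. A Poisson variable
with mean $t$ is even and at most $4t$ with probability at least $1/4$. By
\eqref{growth}, the map $e^{-t\cE}-ct^{-n}\id$ is therefore completely
positive for some $c>0$ and all $t\ge1$. Multiplying it by $e^{-s\Delta}$
and using Lemma~\ref{lem:trace}, we obtain the second inequality.

By \eqref{energy} and the choice of $X$, there is $t_0\ge1$ such that the
small modules contribute at most $1/2$ to $\Theta(t,s)$ for all $t\ge t_0$
and $s>0$. The trivial module contributes $1$. Put
$\vartheta(t)=\Theta(t,s_0t^{-b})$, where $s_0$ is so large that
$\vartheta(t_0)<2$. We show that $\vartheta(t)<2$ for all $t\ge t_0$.

Otherwise, take the first $t$ with $\vartheta(t)=2$, so that
$\vartheta'(t)\ge0$. Put $s=s_0t^{-b}$ and $Y=t\cE+s\Delta$. The large
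modules contribute between $1/2$ and $1$ to $\Tr e^{-Y}$. Each eigenvalue $y$
of $Y$ on them has multiplicity at least $d_0$, whence $d_0e^{-y}\le1$. Thus
$\Tr Ye^{-Y}\ge\frac12\log d_0$, and by \eqref{two},
$$
t\vartheta'(t)=-\Tr Ye^{-Y}+(b+1)\Tr s\Delta e^{-Y}
\le-\tfrac12\log d_0+(b+1)n<0,
$$
a contradiction.

The second inequality in \eqref{two} now yields $\Theta(0,s)=O(s^{-n/b})$ as
$s\to0$. Suppose that $R$ contains an irreducible module $M$ with a large
Casimir eigenvalue $\kappa$. Taking $s=1/\kappa$, we get
$\dim M=O(\kappa^{n/b})$. On the other hand, $\dim M\ge c_1\kappa^{1/2}$ with
$c_1>0$ by Weyl's formula, since $L$ is semisimple. As $n/b<1/2$, the numbers
$\kappa$ are bounded. Hence $\dim R<\infty$.
\end{proof}

For a torus, the following description is the classical one \cite{OPT}.

\begin{proposition}\label{prop:connected}
Let $L$ be connected, let $T$ be the identity component of its center, and
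let $Z(R)=\C$. Then $R=\Mat_k\otimes R_\Lambda$, where $\Mat_k=R^T$,
$\Lambda$ is a subgroup of $\widehat T$, and $R_\Lambda$ is the closed span of
unitaries $u_\chi$ of weights $\chi\in\Lambda$, fixed by $[L,L]$. Moreover,
$$
u_\chi u_\psi=\omega(\chi,\psi)\,u_\psi u_\chi
$$
for a nondegenerate alternating bicharacter $\omega$ of $\Lambda$.
\end{proposition}

\begin{proof}
Let $R_\chi$ be the weight spaces of $T$, and $\Lambda=\{\chi:R_\chi\ne0\}$.
These spaces are $L$-invariant, so for $\chi\in\Lambda$ there are
$y_i\in R_\chi$ with $\sum y_iy_i^*=1$. It follows that $\Lambda$ is a group.
For $z\in Z(R^T)$, the element $\beta_\chi(z)=\sum y_izy_i^*$ is the unique
solution of
$$
\beta_\chi(z)\,y=yz\quad\text{for all }y\in R_\chi.
$$
This characterization shows that $\beta$ is an action of $\Lambda$ by
automorphisms of $Z(R^T)$, commuting with $L$ and hence preserving $\tau$.
Its fixed points are central in $R$, so they are scalars.

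The commuting unitaries $\beta_\chi$ can be diagonalized on each isotypic
component of $Z(R^T)$. If $z,z_1$ have the same eigenvalues, then $z^*z$ and
$z^*z_1$ are scalars. So the joint eigenspaces are lines. The semisimple group
$L/T$ preserves these lines and therefore acts on them trivially. Thus
$Z(R^T)=\C$, and $R^T=\Mat_k$ by Proposition~\ref{prop:semisimple}.

Let $R_\Lambda$ be the commutant of $R^T$ in $R$. The torus $T$ acts on it
ergodically, so each weight space is spanned by a unitary, which must be fixed
by $[L,L]$. The commutators of these unitaries are scalars, and $\omega$ is
nondegenerate because $Z(R)=\C$.
\end{proof}

\section{Infinite-dimensional Schur--Weyl duality}
\label{duality}

Let $\pi$ be a tensor module in a space $\cH$, with dual group $K$. For
$g\in K$, let $U_g$ be a unitary such that
$U_g\pi(a)U_g^*=\pi(\al_ga)$. It is unique up to a scalar and commutes with
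$\sinf$. For a closed subgroup $L\subset G$, put $B_L=\pi(A^L)''$. By
Proposition~\ref{prop:parity}, $\pi(\sinf)''=B_G$.

\begin{theorem}\label{th:main}
Every tensor module is of exactly one of the following types.
\begin{enumerate}
\item[\rm(i)] It has no irreducible $\sinf$-subrepresentations.
\item[\rm(ii)] The group $K$ is compact, $U$ is a continuous projective
representation, and $U(K)'=\pi(\sinf)''$. Thus
$$
\cH=\bigoplus_\mu\Pi_\mu\otimes M_\mu,
$$
where the $M_\mu$ are pairwise nonequivalent finite-dimensional irreducible
projective representations of $K$, and the $\Pi_\mu$ are pairwise nonequivalent
irreducible representations of $\sinf$.
\item[\rm(iii)] It is a direct sum of irreducible representations of $\sinf$,
each of infinite multiplicity. There are commuting $g,h\in K$ with
$U_gU_h=\zeta U_hU_g$, where $\zeta$ is not a root of unity. There is a closed
subgroup $H\supset K$ such that
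$$
\pi(\sinf)''=B_H,\qquad U(K\cap H^0)'=B_{H^0},
$$
so that the duality holds up to the finite group $H/H^0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove the theorem with $A^G$ in place of $\sinf$. In this form it holds for
any compact Lie group $G$, any finite-dimensional unitary $G$-modules
$E_0,E_1,\dots$, and any irreducible representation of
$A=\bigcup_N\End(E_0\otimes\dots\otimes E_N)$; this generality is needed in
Section~\ref{chains}. The three types clearly exclude each other. Assume that
$\pi$ contains an irreducible representation $\si$ of $A^G$.

\smallskip
{\it Step 1: an ergodic action.} Let ${\cal M}$ be the enveloping von Neumann
algebra of the norm closure of $A$. The automorphisms $\al_g$ and all
representations of $A$ extend normally to ${\cal M}$. The weak closure of $A^G$
in ${\cal M}$ is the enveloping algebra of the norm closure of $A^G$. Let $e$
be the support in it of a vector state of $\si$. This is a minimal projection
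of that algebra, it is fixed by $G$, and it is nonzero in exactly those
representations that contain $\si$.

Let $\cC\subset{\cal M}$ be the $C^*$-algebra generated by $A$ and $e$. The
action of $G$ on $\cC$ is continuous. For every closed $L\subset G$, the
algebra $\cC^L$ lies in the weak closure of $A^L$. Indeed, the average over $L$
of a monomial $a_0ea_1\cdots ea_r$ is a finite sum
$\sum_ja_0^jea_1^j\cdots ea_r^j$, where
$\sum_ja_0^j\otimes\dots\otimes a_r^j$ is an $L$-invariant tensor. Replacing $e$
by a bounded net in $A^G$ converging to it strongly, we approximate this sum
by elements of $A^L$.

Consequently, $\pi(\cC^L)\subset B_L$, and $G$ acts ergodically on
$R=e\,\cC e$. The representation $\theta$ of $R$ in $W=\pi(e)\cH$ is
irreducible, because $\pi$ is.

\smallskip
{\it Step 2: the spectrum is discrete.} Let $x_i$ be a basis of $A_N$
orthonormal for the trace, and put $c_N=\sum x_iex_i^*\in\cC^G$. The space
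$c_NA^Gc_N$ lies in the image of $(A_N\otimes R\otimes A_N)^G$, which is
finite-dimensional by the multiplicity bound. Hence $\pi(c_N)B_G\pi(c_N)$ is
finite-dimensional. So the support of $\pi(c_N)$ is a finite sum of minimal
projections of $B_G$. This support is the projection onto the closed span of
$\pi(A_N)W$, and it increases to $1$. Thus $\cH$ is a direct sum of irreducible
$A^G$-modules.

We will twice use the following observation.
\begin{itemize}
\item[$(*)$] Let $b_N\ge0$ belong to a von Neumann algebra $B$ and have supports
increasing to $1$. If $b_Nxb_N\in B$ for all $N$, then $x\in B$.
\end{itemize}
To see this, multiply by $(b_N+\varepsilon)^{-1}$ on both sides, and let
$\varepsilon\to0$ and then $N\to\infty$.

\smallskip
{\it Step 3: the group $H$.} The group $G$ acts transitively on the spectrum of
$Z(R)$, and $\theta$ defines a point of this spectrum. Let $H$ be its
stabilizer. Clearly, $K\subset H$. The scalar functions
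$z(g)=\theta(\al_gz)$, $z\in Z(R)$, exhaust $C(H\backslash G)$.

Let $a\in A^H$. Write $x=c_Nac_N\in\cC^H$ as $\sum a_jr_jb_j$ with
$a_j,b_j\in A$ and $r_j\in R$. Averaging $\sum a_jzr_jb_j$ over $G$, we get
$$
\int_Gz(g)\,\pi(\al_gx)\,dg\in B_G.
$$
Take for $z$ probability densities concentrating near $H$. Then the integrals
converge to $\pi(x)$, so $\pi(x)\in B_G$. By $(*)$, we conclude that $B_H=B_G$.

Let $Q$ be the quotient of $R$ by the closed ideal generated by
$Z(R)\cap\ker\theta$, and let $r\mapsto[r]$ be the quotient map. The group $H$
acts on $Q$, and $\theta$ factors through $Q$. Sending $r$ to the function
$g\mapsto[\al_gr]$ gives an isomorphism
\beq\label{induced}
R\simeq\{F\in C(G,Q):F(hg)=\al_hF(g)\text{ for }h\in H\}.
\eeq
Indeed, this map is injective since $\tau$ is faithful. Its image is a
$C(H\backslash G)$-module taking all values at every point, so the map is onto
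by a partition of unity. It follows from \eqref{induced} that $Q^H=\C$ and
$Z(Q)=\C$.

\smallskip
{\it Step 4: elements of $K$.} Let $f\in Q$ be a projection with
$\theta(f)\ne0$. Suppose that $h\in H$ fixes $f$ and acts on $fQf$ as $\Ad u$
for a unitary $u\in fQf$. For $w,w_1\in\theta(f)W$ and $a\in A$, we have
$\langle\pi(a)w,w_1\rangle=\langle\theta(f[eae]f)w,w_1\rangle$. Hence the
formula
\beq\label{implement}
U_h\pi(a)w=\pi(\al_ha)\,\theta(u)w
\eeq
preserves inner products. It defines a unitary implementing $\al_h$, so
$h\in K$.

\smallskip
{\it Step 5: the case $\dim Q<\infty$.} Here $Q$ is a matrix algebra, on which
$H$ acts through a continuous projective representation. Step~4 with $f=1$
shows that $K=H$ and that $U$ is continuous. The normal projection
$x\mapsto\int_HU_hxU_h^*\,dh$ onto $U(H)'$ maps the ultraweakly dense algebra
$\pi(A)$ onto $\pi(A^H)$. Thus $U(K)'=B_H=B_G$. The Peter--Weyl theorem gives
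the decomposition in (ii).

\smallskip
{\it Step 6: the case $\dim Q=\infty$.} Put $L=H^0$. The algebra $Q^L$ is
finite-dimensional, since the finite group $H/L$ acts on it ergodically. Write
$1=\sum f_i$ with $f_i$ minimal in $Q^L$. The weak closure of $Q$ in the
representation given by its invariant trace is a factor, since its $H$-finite
central elements lie in $Z(Q)$. Hence the algebras $f_iQf_i$ have trivial
centers, and there are nonzero elements $y\in f_iQf_j$. The average of $y^*y$
over $L$ is a positive multiple of $f_j$. So each $f_i$ generates $Q$ as a
closed ideal, and $\theta(f_i)\ne0$.

For some $f=f_i$, the algebra $D=fQf$ is infinite-dimensional. The action of
$L$ on $D$ is ergodic, so $D=\Mat_k\otimes R_\Lambda$ as in
Proposition~\ref{prop:connected}, with $\Lambda\ne0$. The projection
$P=\theta(f)$, extended by zero to $\cH$, lies in $B_L$, since $f$ lifts to
$R^L$. The algebra $D$ acts irreducibly in $P\cH$.

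Let $\Gamma$ be the group of elements of $L$ acting on $D$ by inner
automorphisms. By Step~4, $\Gamma\subset K$. This group contains $[L,L]$ and
the annihilator $\Lambda^\perp\subset T$. For $\chi\in\Lambda$, the character
$\omega(\chi,\cdot)$ of $\Lambda$ is the evaluation at some $t_\chi\in T$. This
element acts as $\Ad u_\chi$, so $t_\chi\in\Gamma$. Since $\omega$ is
nondegenerate, no nontrivial character of $T$ annihilates $\Gamma\cap T$. Thus
$\Gamma$ is dense in $L$.

A nondegenerate bicharacter of a nonzero lattice has a value
$\zeta=\omega(\chi,\psi)$ that is not a root of unity. The elements $g=t_\chi$
and $h=t_\psi$ commute, so the commutator of $U_g$ and $U_h$ is a scalar. By
\eqref{implement}, it equals $\zeta$. These two operators act in every
multiplicity space of $A^G$. Taking determinants, we see that no such space is
finite-dimensional.

It remains to show that every $x\in U(\Gamma)'$ lies in $B_L$; the inclusions
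$B_L\subset U(K\cap L)'\subset U(\Gamma)'$ are obvious. Choose the basis $x_i$
of $A_N$ to consist of weight vectors of $T$. For $y=P\pi(x_i)^*x\pi(x_j)P$,
there is $\chi\in\widehat T$ such that $U_tyU_t^*=\chi(t)y$ for all
$t\in\Gamma\cap T$. Suppose that $y\ne0$. For $t\in\Lambda^\perp$, the operator
$U_t$ is scalar on $P\cH$, so $\chi\in\Lambda$. Taking $t=t_\psi$, we find that
$y\,\theta(u_\chi)^*$ commutes with $\theta(R_\Lambda)$. By irreducibility, it
lies in $\theta(\Mat_k)$. Hence $y\in\pi(\cC)$.

Put $b_N=\sum\pi(x_i)P\pi(x_i)^*\in B_L$. We have shown that $b_Nxb_N=\pi(r)$
for some $r\in\cC$. This operator commutes with $U(\Gamma)$, so
$\pi(\al_hr)=\pi(r)$ for $h\in\Gamma$, and by continuity for $h\in L$.
Averaging gives $b_Nxb_N\in\pi(\cC^L)\subset B_L$. By $(*)$, $x\in B_L$, and
(iii) holds.
\end{proof}

\begin{theorem}\label{th:complete}
Let $\si$ be an irreducible representation of $\sinf$.
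\begin{enumerate}
\item[\rm(a)] It is contained in a tensor module of type {\rm(ii)} or
{\rm(iii)} if and only if it is not faithful on $\C[\sinf]$.
\item[\rm(b)] If it is contained in a module $\pi$ of type {\rm(ii)}, then every
tensor module over the same $V$ containing $\si$ is equivalent to
$\pi\circ\al_g$ for some $g\in G$.
\item[\rm(c)] Type {\rm(iii)} does not occur for $p+q\le2$. In particular, if
the diagrams occurring in $\si$ have at most two rows, then $\si\simeq\Pi_\mu$
for a module of type {\rm(ii)} over $\C^2$, unique up to the action of $U(2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from Proposition~\ref{prop:occurs} and Theorem~\ref{th:main}.

(b) Let $\pi_1$ be another tensor module containing $\si$. By
Proposition~\ref{prop:parity} for $\pi\oplus\pi_1$, the two copies of $\si$ are
equivalent as $A^G$-modules. So $\pi_1$ defines an irreducible representation
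$\theta_1$ of the same algebra $R$. By \eqref{induced}, where now $Q$ is a
matrix algebra, $\theta_1\simeq\theta\circ\al_g$ for some $g$. Then $\pi_1$ and
$\pi\circ\al_g$ have a common vector state
$a\mapsto\langle\theta_1(eae)w,w\rangle$, so they are equivalent.

(c) In Step~6, the torus $T$ has dimension at most $p+q$ and contains the scalar
matrices, which act trivially. So $\Lambda$ has rank at most $p+q-1$. A nonzero
lattice with a nondegenerate alternating bicharacter has rank at least $2$.
\end{proof}

\medskip\noindent{\bf Remark.} Thus the conjugacy class of $K$ is an invariant
of an irreducible two-row representation. For the representations $\Pi_k$ in
\eqref{old}, we have $K=U(2)$. Indeed, let $\phi$ be the state of $A$ given by a
vector $v$ from a finite level of $\Pi_k\subset\pi$, and let $\bar\phi$ be its
average over $G$. At every later level, the states $\phi\circ\al_g$ are
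supported by $v\otimes M_{k+1}$, so $\phi\circ\al_g\le(k+1)\bar\phi$. Hence all
$\pi\circ\al_g$ embed into one separable representation. So the closed subgroup
$K$ has at most countable index in the connected group $U(2)$.

\section{Inductive limits without equivariance}
\label{chains}

From now on, $V=\C^d$ with $d\ge2$, and $G=U(d)$.

\begin{definition}
An $\sN$-equivariant isometry $J:V^{\otimes N}\to V^{\otimes(N+m)}$, $m\ge1$, is
an embedding with symbol $\varphi:G\to\C$ if
$$
J^*g^{\otimes(N+m)}J=\varphi(g)\,g^{\otimes N}\quad\text{for all }g\in G.
$$
\end{definition}

The Schur--Weyl embeddings of \cite{TV}, including the generalized ones, have
powers of the determinant as symbols. For any unit vector
$\xi\in V^{\otimes m}$, the {\it tensor embedding} $v\mapsto v\otimes\xi$ has
the symbol $\langle g^{\otimes m}\xi,\xi\rangle$.

\begin{theorem}\label{th:chains}
Let $\Pi$ be the representation of $\sinf$ in the limit of a chain of embeddings
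$J_n:V^{\otimes N_{n-1}}\to V^{\otimes N_n}$ with symbols $\varphi_n$. Suppose
that $\Pi$ has an irreducible subrepresentation. Then
\beq\label{K}
K=\Big\{g\in U(d):\sum_n\big(1-|\varphi_n(g)|\big)<\infty\Big\}
\eeq
is a closed subgroup. The operators $g^{\otimes N_n}$, $g\in K$, multiplied by
suitable scalars, converge to a continuous projective representation $U$ of
$K$. We have $\Pi(\sinf)'=U(K)''$, and the space decomposes as in
Theorem~{\rm\ref{th:main}(ii)}.
\end{theorem}

\begin{proof}
Let ${\cal S}_n$ be the span of the operators $g^{\otimes N_n}$, that is, the
commutant of ${\mathfrak S}_{N_n}$. Let $P_n$ be the projection onto the $n$th
space of the chain. The map $x\mapsto(P_nxP_n)$ identifies $\Pi(\sinf)'$ with
the space of bounded sequences $x_n\in{\cal S}_n$ such that
\beq\label{limit}
x_{n-1}=\Psi_n(x_n),\quad\text{where }
\Psi_n(g^{\otimes N_n})=\varphi_n(g)\,g^{\otimes N_{n-1}}.
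\eeq
A matrix over $\Pi(\sinf)'$ is positive if and only if all its compressions are.

Next we build an incomplete tensor product with the same commutant. Put
$J_n^g=g^{\otimes N_n}J_n(g^{-1})^{\otimes N_{n-1}}$. Then
$(J_n^h)^*J_n^g=\varphi_n(h^{-1}g)$. So the span $I_n$ of the operators $J_n^g$
is a unitary $G$-module, and $v\otimes J\mapsto Jv$ embeds
$V^{\otimes N_{n-1}}\otimes I_n$ equivariantly into $V^{\otimes N_n}$. Put
$$
E_0=V^{\otimes N_0},\qquad E_n=I_n\oplus V^{\otimes(N_n-N_{n-1})},\qquad
\xi_n=J_n\in E_n.
$$
Then $\langle g\xi_n,\xi_n\rangle=\varphi_n(g)$. By induction,
$E_0\otimes\dots\otimes E_n$ and $V^{\otimes N_n}$ have the same irreducible
constituents, so $G$ spans the same algebra ${\cal S}_n$ in both.

Let $\pi$ be the irreducible representation of
$A=\bigcup\End(E_0\otimes\dots\otimes E_n)$ in the incomplete tensor product
with distinguished vectors $\xi_n$. Its commutant $\pi(A^G)'$ is again described
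by \eqref{limit}. We obtain a unital complete order isomorphism
$\pi(A^G)'\simeq\Pi(\sinf)'$. Such a map is a $*$-isomorphism \cite{Ch}, and is
therefore normal. In particular, $\pi(A^G)'$ has a minimal projection, so $\pi$
is not of type (i).

If a unitary $U_g$ implements $\al_g$ in $\pi$, then its compressions have the
form $c_ng$, where $c_{n-1}=\varphi_n(g)c_n$ and $|c_n|\to1$. Conversely, such
numbers $c_n$ define an implementing unitary as the strong limit of the
operators $c_ngP_n$. They exist exactly when the series in \eqref{K} converges.
So \eqref{K} is the dual group of $\pi$. If $g$ and $h$ commute, then so do the
compressions of $U_g$ and $U_h$, and hence these operators themselves. This
excludes type (iii). Thus $\pi$ is of type (ii), and the isomorphism of
commutants transfers all the assertions to $\Pi$.
\end{proof}

For a chain of Schur--Weyl embeddings, $|\varphi_n|\equiv1$, and an inductive
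limit of irreducible submodules is an irreducible subrepresentation. So
$K=U(d)$, and for $d=2$ we recover \eqref{old}.

\section{Examples of the three types}
\label{examples}

\noindent{\bf Example 1.} Let $d=2$, and take the tensor embeddings with
$\xi_n=(e_1^{\otimes2^n}+e_2^{\otimes2^n})/\sqrt2$. For
$g=\operatorname{diag}(1,z)$, we have $\varphi_n(g)=(1+z^{2^n})/2$. So $g\in K$
if $z$ is a dyadic root of unity, and $g\notin K$ if $z=e^{2\pi i/3}$. The group
$K$ is not closed, and by Theorem~\ref{th:chains} the module is of type (i).

\medskip
The next argument is a simple case of the use of observables at infinity, as in
\cite{AHKT}.

\begin{proposition}\label{prop:all}
Let $K\subset U(d)$ be a closed subgroup containing the scalars. There is a unit
tensor $\xi$ such that, for any $SU(d)$-invariant unit tensors $\eta_j$, the
chain of tensor embeddings given by $\xi,\eta_1,\xi,\eta_2,\dots$ yields a module
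of type {\rm(ii)} with dual group $K$.
\end{proposition}

\begin{proof}
Like any closed subgroup of a compact Lie group, the image of $K$ in $PU(d)$ is
the stabilizer of a vector $v$ in a finite-dimensional module $E$. The module
$E\oplus\C$ embeds into $V^{\otimes m}\otimes\det^{-m/d}$ for large $m$ divisible
by $d$. Let $\xi$ be the normalized image of $v\oplus1$, with symbol $\varphi$.
Then $K=\{g:|\varphi(g)|=1\}$, and by \eqref{K} this is the dual group. All the
distinguished vectors are eigenvectors of $K$. So $K$ acts continuously, and
$U(K)'=B_K$ as in Step~5.

Let $a\in A^K$. Let $p_1,\dots,p_r\in A$ be the projections onto $\xi$ in $r$
different blocks carrying $\xi$. As these blocks go to infinity, the invariant
operators $\int\al_g(ap_1\cdots p_r)\,dg$ converge weakly to
$\int|\varphi(g)|^{2r}\al_g(a)\,dg$. Dividing by $\int|\varphi|^{2r}$ and letting
$r\to\infty$, we get $\pi(a)\in B_G$. Thus $B_K=B_G$.
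\end{proof}

\begin{proposition}\label{prop:torus}
There is a tensor module over $\C^3$ of type {\rm(iii)} in which
$\pi(\sinf)'\ne U(K)''$.
\end{proposition}

\begin{proof}
Let $|\zeta|=1$, where $\zeta$ is not a root of unity. In $W=l^2(\Z)$, let $u_0$
be the multiplication by $\zeta^k$, let $u_1$ be the shift, and put
$u_2=(u_0u_1)^{-1}$. Then $u_iu_{i+1}=\zeta u_{i+1}u_i$ for $i\in\Z/3$. The
operator $u_0^3$ has simple point spectrum and is proportional to
$(u_0u_1^{-1})(u_0u_2^{-1})$. It follows that the operators $u_iu_j^{-1}$ act
irreducibly.

Let $\Omega=(\Z/3)^{\mathbb N}$, with the uniform measure. Regard $L^2(\Omega)$ as
the incomplete tensor power of $\C^3$ with distinguished vector
$(e_0+e_1+e_2)/\sqrt3$. For words $x,y$ of length $N$, let $E_{xy}\in A_N$ be the
matrix units, and put $u_x=u_{x_1}\cdots u_{x_N}$. The formulas
$$
\pi(E_{xy})=E_{xy}\otimes u_xu_y^{-1}
$$
agree for different $N$ and define a representation of $A$ in
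$L^2(\Omega)\otimes W$. We have $\pi(s_k)=\tilde s_k\otimes1$, where
$\tilde s_k$ is the ordinary transposition multiplied by one of $1,\bar\zeta,\zeta$,
according to the value of $x_{k+1}-x_k$. Let $B$ be the von Neumann algebra
generated by the $\tilde s_k$. It commutes with the operator $\gamma$ that adds
$1$ to all letters.

Place a two-letter matrix unit $E_{yx}$ at the positions $n,n+1$. Its image
under $\pi$ is $E_{yx}\prod_{k<n}\epsilon^{(k)}\otimes u_yu_x^{-1}$. Here
$\epsilon^{(k)}$ is the diagonal operator at the $k$th position whose entries are
the commutators of $u_0,u_1,u_2$ with $u_yu_x^{-1}$. If $y$ is not a
rearrangement of $x$, then $u_yu_x^{-1}$ is not scalar. By irreducibility, the
three entries are not all equal, and the image tends weakly to $0$ as
$n\to\infty$. Otherwise it tends to the scalar $\frac19u_yu_x^{-1}$. Hence
$$
\pi\big((1,n)(2,n+1)\big)\to\tfrac19(1+s_1-\delta)\otimes1
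$$
weakly, where $s_1$ is the ordinary transposition and $\delta$ is the indicator
of $x_1=x_2$. The spectral projections of the limit give $\delta,s_1\in B$, and
so $s_1\tilde s_1\in B$. Conjugating, we see that $B$ contains all functions of
the differences $x_k-x_l$, and then all ordinary permutations.

Thus an element of $B'$ has the form $\sum_{j=0}^2f_j\gamma^j$, where the
functions $f_j$ are invariant under $\sinf$. By the Hewitt--Savage law they are
constant. Therefore,
$$
\pi(\sinf)'=\C[\gamma]\otimes{\cal B}(W).
$$
An element of $\pi(A)'$ commutes also with $L^\infty(\Omega)$ and with
$E_{ik}\otimes u_iu_k^{-1}$, so it is scalar. Thus $\pi$ is a tensor module. It
has three irreducible $\sinf$-components, each of infinite multiplicity.

Let $g\in K$. Since $U_g$ commutes with $B\otimes1$, the matrix $g\otimes g$
commutes with all functions of $x_2-x_1$. The only decomposable tensors in the
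range of $\delta$ are the multiples of $e_i\otimes e_i$. It follows that $g$ is
monomial and shifts the letters by some $j$. Then $U_g=\gamma^j\otimes w$, and
$wu_iu_k^{-1}w^*$ is proportional to $u_{i+j}u_{k+j}^{-1}$. Hence $wu_0^3w^*$ is
proportional to $u_j^3$. Since $u_1^3$ and $u_2^3$ have no eigenvectors, $j=0$.
So $\gamma\otimes1\notin U(K)''$.
\end{proof}

By Theorem~\ref{th:complete}(b), the three components of this module lie in no
module of type (ii) over $\C^3$. So Theorem~\ref{th:complete}(c) does not extend
to three rows.

\section{The Coxeter--Laplace operator}
\label{laplacian}

Let $L_N=\sum_{k=1}^N(1-s_k)$, where $s_N$ is understood as $(N,1)$. Let $\la_N$
be its largest eigenvalue in $(\C^2)^{\otimes N}$. For even $N$, the corresponding
eigenvector is $SU(2)$-invariant \cite{LM}, and $\la_N/N\to2\log2$ \cite{YY}.
Tsilevich and Vershik constructed representations of $\sinf$ in which the limit
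of $L_N/N$ is arbitrarily close to $2\log2$, and asked for one in which this value
is attained. Letting the jumps in their construction grow gives such a
representation, with any prescribed dual group.

\begin{proposition}
For every closed subgroup $K\subset U(2)$ containing the scalars, there is a module
of type {\rm(ii)} with dual group $K$ in which $L_N/N\to2\log2$ strongly. For
$K=U(2)$, it is a limit of generalized Schur--Weyl embeddings in the sense of
\cite{TV}.
\end{proposition}

\begin{proof}
In Proposition~\ref{prop:all}, let $\eta_j$ be the top eigenvector of $L_{2j+2}$.
The first $N$ positions meet $O(\sqrt N)$ blocks. The blocks carrying $\xi$,
together with the last incomplete block, occupy $O(\sqrt N)$ positions. So $L_N$
differs by an operator of norm $O(\sqrt N)$ from the sum of the periodic operators
of the complete blocks carrying $\eta_1,\dots,\eta_r$. A fixed vector $v$ from a
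finite level is an eigenvector of all but a bounded number of these. Hence
$$
L_Nv=\sum_{j\le r}\la_{2j+2}\,v+O(\sqrt N)=(2\log2)Nv+o(N).
$$
Since $\|L_N/N\|\le2$, the convergence extends to the whole space. For $K=U(2)$,
all the distinguished vectors are $SU(2)$-invariant.
\end{proof}

The value $2\log2$ is taken here from \cite{YY}; we do not address the other problem
posed in \cite{TV}, that of deriving it by representation theory.

\end{document}
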